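\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nrp}{Nrp}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}

\newcommand{\E}{\mathsf{E}_6}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\newcommand{\gAut}{\mathbf{Aut}}
\newcommand{\gGL}{\mathbf{GL}}
\newcommand{\gSL}{\mathbf{SL}}
\newcommand{\gPGL}{\mathbf{PGL}}
\newcommand{\gPGSp}{\mathbf{PGSp}}
\newcommand{\gSpin}{\mathbf{Spin}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\gmu}{\boldsymbol{\mu}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

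\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{examples}[proposition]{Examples}

\title{Induced groups and the rationality problem in type $\mathsf{E}_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20G15, 20G41, 14E08, 11E72}

\keywords{Algebraic group of type $\mathsf{E}_6$, rationality problem,
  $R$-equivalence, automorphism of finite order, Galois descent, weak
  approximation.}

\begin{document}
\begin{abstract}
We show that simple algebraic groups of type $\E$ need not be retract
rational. There are counterexamples of inner and of outer type, both
simply connected and adjoint, and in the outer case the Tits algebras
can be trivial. The groups are obtained by descent along an
automorphism of order~$3$ or~$2$. The proof rests on a general result
in characteristic zero: if a simply connected group over $k((t))$ is
induced by an automorphism of finite order with anisotropic fixed
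group $H$, then its group of $R$-equivalence classes is $H(k)/R$.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a simple algebraic group over a field $F$ of characteristic
zero. The variety of $G$ is unirational, and the rationality problem
asks whether it is rational. The usual obstruction is the group
$G(F)/R$ of $R$-equivalence classes, which is trivial when $G$ is
rational, stably rational or merely retract rational (see
\cite[\S5]{Gille:09} or \cite[\S2]{Ces}). Among the classical groups,
this obstruction was first found to be nontrivial in type
$\mathsf{A}_n$, through Platonov's work \cite{Platonov} on $SK_1$.
Further examples are given in \cite{Merkurjev}, \cite{Gille:97},
\cite{CM} and \cite{BMT}. For type $\E$ the results in the literature
are positive. Chernousov and Platonov \cite{CP} proved that many
isotropic groups are rational, and Garibaldi \cite{Garibaldi} proved
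that the simply connected groups of index ${}^2\mathsf{E}_{6,1}^{29}$
are stably rational. The solution of the Tits--Weiss conjecture by
Alsaody--Chernousov--Pianzola \cite{ACP} and by Thakur \cite{Thakur}
shows that $G(F)/R=1$ for every adjoint group of type ${}^1\E$ with
trivial Tits algebras, isotropic or not. To our knowledge, no
non-rational group of type $\E$ has been found so far. In this paper
we construct groups of type $\E$ with $G(F)/R\neq1$ in each of the
four possible cases: inner or outer, simply connected or adjoint.

Our construction has an analogue in the work of Knus and Tignol \cite{KT} on
triality. They turn an outer automorphism of order~$3$ of a group of
type ${}^3\mathsf{D}_4$ into a descent datum, and conclude that the
group is \emph{induced} along a cyclic extension from a smaller
structure, whose automorphism group is the group of fixed points. We
carry out a similar induction for an arbitrary automorphism of finite
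order~$n$, along the extension $k((t^{1/n}))/k((t))$, and show that
the fixed group $H$ controls $R$-equivalence on the induced group $G$.
More precisely, if $G$ is simply connected and $H$ is anisotropic,
then by Theorem~\ref{th:main}
\begin{equation}
  \label{eq:intro}
  H(k)/R\;\cong\; G\bigl(k((t))\bigr)/R.
\end{equation}
For $n=1$ this is a case of Gille's specialization theorem
\cite{Gille:04}. For $n>1$ specialization only yields a map to the
$R$-equivalence classes of the ambient group over $k$, and the point
of~\eqref{eq:intro} is that the classes of $H$ survive. Thus a group
$H$ of classical type can obstruct the rationality of an exceptional
group.

With an inner automorphism of order~$3$ we obtain in
Theorem~\ref{th:inner} simply connected groups of type ${}^1\E$ for
which $G(F)/R$ is cyclic of order~$3$, generated by the center. For a
suitable choice of the parameters, their adjoint groups also have
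nontrivial $R$-equivalence classes. With an outer automorphism of
order~$2$ we obtain in Theorem~\ref{th:outer} examples of type
${}^2\E$ whose Tits algebras are trivial, so the theorem of \cite{ACP}
and \cite{Thakur} does not extend to outer forms. All the examples are
defined over rational function fields (Corollary~\ref{cor:final}).

Induced groups are defined in \S\ref{sec:induced}, and
\eqref{eq:intro} is proved in \S\ref{sec:R}. In \S\ref{sec:fixed} we
study $R$-equivalence on the two kinds of fixed groups that we need.
The results on type $\E$ are derived in \S\ref{sec:E6}.

All fields have characteristic zero. For algebras with involution and
Tits algebras we refer to \cite{BoI}. Brauer groups are written
additively, and $\omega$ denotes a primitive cube root of unity.

\section{Induced groups}
\label{sec:induced}

Let $G_0$ be a connected semisimple group over a field $k$, and let
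$\varphi\colon\gmu_n\to\gAut(G_0)$ be a homomorphism. An action of
$\gmu_n$ on a $k$-algebra is the same as a $(\Z/n\Z)$-grading, so
$\varphi$ defines a grading of $k[G_0]$. For any $(\Z/n\Z)$-graded
commutative $k$-algebra $S$, we write $G_0(S)^\varphi$ for the
subgroup of $G_0(S)$ consisting of the homomorphisms $k[G_0]\to S$
that preserve degrees. These are the points fixed under the
simultaneous action of $\gmu_n$ on $G_0$ and on $S$.

The group \emph{induced} by $(G_0,\varphi)$ is the semisimple group
scheme $G$ over $k[t,t^{-1}]$ defined by
\[
G(S)=G_0\bigl(S[z]/(z^n-t)\bigr)^\varphi
\]
for every commutative $k[t,t^{-1}]$-algebra $S$, where $S$ has
degree~$0$ and $z$ has degree~$1$. In other words, $G$ is the twist of
$G_0$ by the $\gmu_n$-torsor $z^n=t$. From now on we let $F=k((t))$.
We have
\[
G\bigl(k(t)\bigr)=G_0\bigl(k(z)\bigr)^\varphi
\qquad\text{and}\qquad
G(F)=G_0\bigl(k((z))\bigr)^\varphi.
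\]
The \emph{fixed group} is the subgroup $H\subset G_0$ of fixed points
of $\gmu_n$. After scalar extension it is a subgroup of $G$, so
$H(k)\subset G\bigl(k(t)\bigr)\subset G(F)$. If $G_0$ is simply
connected, then $H$ is connected and reductive by a theorem of
Steinberg \cite[Th.~8.1]{Steinberg}.

\begin{examples}
\quad(i) Suppose $\omega\in k$. A symmetric composition $\Sigma$ of
dimension~$8$ with norm $q$ defines an outer automorphism of order~$3$
of $G_0=\gSpin(q)$. The induced group is the automorphism group of the
cyclic composition induced by $\Sigma$ along $k((z))/F$ in the sense
of \cite[\S2]{KT}, and $H=\gAut(\Sigma)$; compare
\cite[Prop.~4.3]{KT}.
\smallbreak\par\noindent
(ii) Every semisimple group over $F$ is induced by some pair
$(G_0,\varphi)$: in the language of Gille and Pianzola \cite{GP}, it
is a loop group. We do not need this fact, but it indicates the scope
of Theorem~\ref{th:main}.
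\end{examples}

We also fix some notation concerning $R$-equivalence. For a field $K$,
let $\Lambda_K\subset K(s)$ be the ring of rational functions that are
defined at $s=0$ and at $s=1$. If $X$ is a connected linear algebraic
group over $K$, the elements $g(1)$ with $g\in X(\Lambda_K)$ and
$g(0)=1$ form a normal subgroup $RX(K)$ of $X(K)$, and $X(K)/R$ is the
quotient. Any two rational points of $\PP^1$ can be used instead of
$0$ and $1$. For $\lambda\in\Lambda_K^\times$ we have
\begin{equation}
  \label{eq:norms}
  \frac{\lambda(1)}{\lambda(0)}=
  \prod_P\Bigl(\frac{P(1)}{P(0)}\Bigr)^{v_P(\lambda)},
\end{equation}
where $P$ runs over the monic irreducible polynomials other than $s$
and $s-1$. Each $P(1)/P(0)$ is a norm from the field $K(P)=K[s]/(P)$.
As in \cite{Merkurjev} and \cite{Gille:97}, this formula will serve to
bound the image of $RX(K)$ under connecting maps.

\section{$R$-equivalence on induced groups}
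\label{sec:R}

We keep the notation $G_0$, $\varphi$, $G$, $H$ of
\S\ref{sec:induced}, and we let $m$ be the exponent of the fundamental
group of $G_0$.

\begin{theorem}
  \label{th:main}
  Assume $H$ is connected and anisotropic. The homomorphism
  \[
  H(k)/R\to G(F)/R
  \]
  is onto, and the order of each element in its kernel divides $m$. In
  particular, it is an isomorphism if $G_0$ is simply connected.
\end{theorem}

We need three lemmas. The first two are variants of standard facts
from Bruhat--Tits theory.

\begin{lemma}
  \label{lem:integral}
  If $H$ is anisotropic, then $G(F)=G_0\bigl(k[[z]]\bigr)^\varphi$.
\end{lemma}

\begin{proof}
  Suppose $g\in G(F)$ is not in $G_0(k[[z]])$. Let
  $\mathfrak g=\Lie(G_0)$, and let $\mathfrak p\subset\mathfrak g$ be
  the reduction modulo $z$ of
  $\mathfrak g[[z]]\cap\Ad(g)\bigl(\mathfrak g[[z]]\bigr)$. Over a
  finite extension of $k$ that splits $G_0$, the Cartan decomposition
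  gives $g=c_1\chi(z)c_2$, where $c_1$, $c_2$ are integral and $\chi$
  is a nontrivial cocharacter. Then $\mathfrak p$ is the conjugate by
  $c_1(0)$ of the sum of the weight spaces of $\chi$ of weight
  $\leq0$. Therefore $\mathfrak p$ is the Lie algebra of a proper
  parabolic $k$-subgroup $Q\subset G_0$. Since $g$ is fixed under
  $\gmu_n$, the group $Q$ is stable under $\gmu_n$.

  The Levi subgroups of $Q$ form a torsor under its unipotent radical
  $U$. In characteristic zero, the first cohomology set of a finite
  group with values in a unipotent group is trivial. Hence the
  $\gmu_n$-stable Levi subgroups form a torsor under $U^{\gmu_n}$, and
  one of them is defined over $k$. The sum of the coroots of the roots
  in $U$ is a nontrivial cocharacter of the center of this Levi
  subgroup. It is canonically determined, hence defined over $k$ and
  fixed under $\gmu_n$. Thus $H$ is isotropic.
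\end{proof}

\begin{lemma}
  \label{lem:local}
  Let $X$ be a connected semisimple group over a field $\kappa$, and
  let $O=\kappa[[\pi]]$ and $K=\kappa((\pi))$. Let
  $X(K)^+\subset X(K)$ be the normal subgroup generated by the
  unipotent elements. For every $g\in X(K)$ there is a cocharacter
  $\chi$ of $X$ defined over $\kappa$ such that
  \[
  g\in X(K)^+\cdot\chi(\pi)\cdot X(O).
  \]
  If $m$ annihilates the fundamental group of $X$, then
  $g^m\in X(K)^+\cdot X(O)$.
\end{lemma}

\begin{proof}
  Let $T$ be a maximal split torus of $X$ and let $Z$ be its
  centralizer. The group $Z/T$ is anisotropic over $\kappa$, hence it
  is anisotropic over $K$ and $(Z/T)(K)=(Z/T)(O)$. Since $T$ is split,
  $Z(O)\to(Z/T)(O)$ is onto, so $Z(K)=T(K)Z(O)$. By
  \cite[\S6]{BT} we have $X(K)=X(K)^+Z(K)$. Thus
  $g\in X(K)^+\chi(\pi)c$ for some cocharacter $\chi$ of $T$ and some
  $c\in Z(O)$. As $c$ commutes with $\chi(\pi)$, we get
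  $g^m\in X(K)^+\chi(\pi)^mc^m$. Now $\chi^m$ lifts to the simply
  connected cover of $X$, and in a simply connected group the rational
  points of a split torus are products of unipotent elements
  \cite[\S6]{BT}. Therefore $\chi(\pi)^m\in X(K)^+$.
\end{proof}

The next lemma is the main step. It says that two points of $H$ joined
by an equivariant rational curve in a simply connected group $G_0$ are
joined by a rational curve inside $H$. The device of deforming the
gluing datum of a torsor on $\PP^1$ through unipotent elements is
borrowed from \cite{Gille:02} and \cite{FP}.

\begin{lemma}
  \label{lem:key}
  Assume $H$ is connected. If $\gamma\in G_0\bigl(k(z)\bigr)^\varphi$
  is defined at $z=0$ and at $z=\infty$, then $\gamma(0)$ and
  $\gamma(\infty)$ lie in $H(k)$, and
  \[
  \gamma(0)^m\equiv\gamma(\infty)^m\bmod RH(k).
  \]
\end{lemma}

\begin{proof}
  The first claim holds because $0$ and $\infty$ are fixed under
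  $\gmu_n$. Choose a nonconstant squarefree polynomial $f\in k[t]$
  with $f(0)\neq0$ such that $\gamma$ is defined on the affine open
  subset $U\subset\PP^1$ obtained by removing the zeros of $f(z^n)$.
  Note that $U$ contains $0$ and $\infty$. For a noetherian
  $k$-algebra $S$, let $O_S$ be the $f(z^n)$-adic completion of $S[z]$
  and let $K_S=O_S[1/f(z^n)]$.

  For each monic irreducible factor $P$ of $f$, let $O_P$ be the
  completion of $k[t]$ at $P$ and let $K_P$ be its field of fractions.
  Then
  \[
  G_0(O_k)^\varphi=\prod_PG(O_P)\qquad\text{and}\qquad
  G_0(K_k)^\varphi=\prod_PG(K_P).
  \]
  Over $O_P$, which is a ring of formal power series, the torsor
  $z^n=t$ is extended from the residue field, hence so is $G$. We may
  thus apply Lemma~\ref{lem:local} at each $P$ and write
  \[
  \gamma^m=\exp(Y_1)\cdots\exp(Y_l)\cdot c
  \]
  with $c\in G_0(O_k)$ and with nilpotent elements
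  $Y_i\in\prod_P\Lie(G)(K_P)$. Let $\Lambda=\Lambda_k$, in
  degree~$0$, and set
  \[
  u=\exp(sY_1)\cdots\exp(sY_l)\in G_0(K_\Lambda)^\varphi.
  \]
  By formal gluing \cite{BL}, the trivial $G_0$-torsors over
  $U_\Lambda$ and over $O_\Lambda$ can be patched along $u$. We obtain
  a $G_0$-torsor $\mathcal E$ over $\PP^1_\Lambda$ whose set of
  sections over $\PP^1_S$, for any noetherian $\Lambda$-algebra $S$,
  is
  \begin{equation}
    \label{eq:sections}
    \{\sigma\in G_0(U_S)\mid u^{-1}\sigma\in G_0(O_S)\}.
  \end{equation}
  For $s=0$ there is the section $1$, and for $s=1$ there is the
  section $\gamma^m$.

  We claim that $\mathcal E$ is trivial. Choose an embedding
  $G_0\subset\gGL_N$. The vector bundle associated to $\mathcal E$ is
  trivial on the two closed fibers of $\PP^1_\Lambda$. Since $\Lambda$
  is a semilocal domain, this bundle is trivial, by cohomology and
  base change. So $\mathcal E$ is the pull-back of
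  $\gGL_N\to\gGL_N/G_0$ along a morphism
  $\PP^1_\Lambda\to\gGL_N/G_0$. The target is affine because $G_0$ is
  reductive, hence this morphism factors through
  $\operatorname{Spec}\Lambda$. Thus $\mathcal E$ is the pull-back of
  its restriction to $z=\infty$, which is trivial because
  $\infty\in U$. The claim follows.

  Two sections of $\mathcal E$ over $\PP^1_S$ differ by an element of
  $G_0(\PP^1_S)=G_0(S)$. Therefore, for each $S$ the
  set~\eqref{eq:sections} contains exactly one element with value~$1$
  at $z=\infty$. Let $\sigma$ be this element for $S=\Lambda$. If $k'$
  is the field obtained by adjoining the $n$-th roots of unity to $k$,
  then $\gmu_n(k')$ acts on the set~\eqref{eq:sections} for
  $S=\Lambda\otimes_kk'$, because it fixes $u$. By uniqueness it fixes
  $\sigma$. Consequently, the value $h$ of $\sigma$ at $z=0$ lies in
  $H(\Lambda)$. Again by uniqueness, $\sigma$ specializes to $1$ for
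  $s=0$ and to $\gamma^m\gamma(\infty)^{-m}$ for $s=1$. Hence $h(0)=1$
  and $h(1)=\gamma(0)^m\gamma(\infty)^{-m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
  By Lemma~\ref{lem:integral}, reduction modulo $z$ defines a
  homomorphism
  \[
  \red\colon G(F)\to H(k),
  \]
  which is the identity on $H(k)$. Its kernel consists of the elements
  $\exp(Y)$ with $Y\in z\Lie(G_0)[[z]]$ fixed under $\gmu_n$. Hence
  each element of the kernel is an $N$-th power, for every $N$. Take
  for $N$ the order of the automorphism group of the root system of
  $G$. Each maximal torus $T$ of $G_F$ is split by an extension $F'$
  of degree dividing $N$, so $N$-th powers in $T(F)$ are norms from
  $T(F')$, and they lie in $RG(F)$. Unipotent elements also lie in
  $RG(F)$. By the Jordan decomposition, $RG(F)$ contains all the
  $N$-th powers, hence the kernel of $\red$. This proves surjectivity.

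  To prove the assertion about the kernel, it suffices to show that
  for every $g\in G\bigl(F(s)\bigr)$ defined at $s=0$ and at
  $s=\infty$,
  \begin{equation}
    \label{eq:goal}
    \bigl(\red g(0)\bigr)^m\equiv\bigl(\red g(\infty)\bigr)^m
    \bmod RH(k).
  \end{equation}
  Choose finitely many homogeneous generators $\xi_j$ of $k[G_0]$, of
  degrees $d_j$. The subgroup $H$ is defined by the vanishing of the
  $\xi_j$ with $d_j\neq0$. The coordinates of
  $g\in G_0\bigl(k((z))(s)\bigr)^\varphi$ can be written as
  \[
  \xi_j(g)=p_j/q\qquad\text{with $q\in F[s]$, $p_j\in z^{d_j}F[s]$,
    $q(0)\neq0$, $\deg p_j\leq\deg q$.}
  \]
  We disregard the indices $j$ with $p_j=0$. For each real number $r$,
  consider the valuation $v_r$ on $k((z))(s)$ given on polynomials by
  \[
  v_r\Bigl(\sum_ic_is^i\Bigr)=\min_i\bigl(\ord_z(c_i)+ri\bigr).
  \]
  The monomials $cz^ls^i$ (with $c\in k^\times$) of a polynomial at
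  which this minimum is attained will be called its \emph{dominant
    terms} at $r$. Call $r$ \emph{critical} if $q$ or some $p_j$ has
  more than one dominant term at $r$. There are only finitely many
  critical values, and they are rational.

  We first show that
  \begin{equation}
    \label{eq:bounded}
    v_r(p_j/q)\geq0\qquad\text{for all $j$ and $r$.}
  \end{equation}
  Suppose $r=a/b$ is not critical, where $b>0$, $a\equiv0\bmod n$ and
  $b\equiv1\bmod n$. The substitution $z\mapsto z^b$, $s\mapsto z^a$
  defines a graded homomorphism $k((z))[s,1/q]\to k((z))$, which maps
  $p_j/q$ to a series of order $b\,v_r(p_j/q)$. It maps $g$ to an
  element of $G(F)$, so \eqref{eq:bounded} holds for this $r$ by
  Lemma~\ref{lem:integral}. Such numbers $r$ are dense in
  $\mathbb{R}$, hence \eqref{eq:bounded} follows by continuity.

  Thus $g$ has a reduction $g_r$, which is a point of $G_0$ over the
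  residue field of $v_r$. Its $j$-th coordinate is $0$ if
  $v_r(p_j/q)>0$. Otherwise, it is the sum of the dominant terms of
  $p_j$ divided by the sum of the dominant terms of $q$. On an open
  interval $I$ without critical values the dominant terms do not
  change. The function $r\mapsto v_r(p_j/q)$ is then affine and
  nonnegative on $I$, so it is either positive or identically zero. In
  the second case the dominant terms of $p_j$ and $q$ differ by a
  factor in $k^\times$, and $d_j=0$. Therefore $g_r$ is an element
  $h_I\in H(k)$ that does not depend on $r\in I$. For $r$ large, the
  terms of degree~$0$ in $s$ prevail and $g_r=\red g(0)$. Similarly,
  $g_r=\red g(\infty)$ for $-r$ large.

  It remains to compare the elements $h_-$ and $h_+$ attached to the
  intervals on the left and on the right of a critical value $r$.
  Write $r=a/b$ in lowest terms with $b>0$. The residue field of $v_r$
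  is $k(y)$ where $y=s^bz^{-a}$, and
  $g_r\in G_0\bigl(k(y)\bigr)^\varphi$ if $y$ is given the degree
  $-a$. If $v_r(p_j/q)>0$, the $j$-th coordinates of $g_r$, $h_-$ and
  $h_+$ are all zero. Suppose $v_r(p_j/q)=0$. For small
  $\varepsilon>0$, the dominant term of a polynomial at
  $r+\varepsilon$ is the one of least degree in $s$ among its dominant
  terms at $r$. So the quotient of the dominant terms of $p_j$ and $q$
  at $r+\varepsilon$ is the leading term $cy^l$ of $\xi_j(g_r)$ at
  $y=0$. Since $lb\varepsilon=v_{r+\varepsilon}(p_j/q)\geq0$, we have
  $l\geq0$. It follows that $g_r$ is defined at $y=0$, with value
  $h_+$. In the same way, $g_r$ is defined at $y=\infty$, with value
  $h_-$. Now substitute $y=z^e$, where $e>0$ and $e\equiv-a\bmod n$.
  This turns $g_r$ into an element of $G_0\bigl(k(z)\bigr)^\varphi$,
  and Lemma~\ref{lem:key} yields $h_+^m\equiv h_-^m\bmod RH(k)$.
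  Passing through all the critical values, we obtain~\eqref{eq:goal}.
\end{proof}

\begin{corollary}
  \label{cor:WA}
  If $G_0$ is simply connected and $H(k)/R\neq1$, then
  $G\bigl(k(t)\bigr)$ is not dense in
  $G\bigl(k((t))\bigr)\times G\bigl(k((t^{-1}))\bigr)$.
\end{corollary}

\begin{proof}
  Let $h\in H(k)$. An element $\gamma\in G\bigl(k(t)\bigr)$ close
  enough to $(h,1)$ satisfies $\gamma(0)=h$ and $\gamma(\infty)=1$. By
  Lemma~\ref{lem:key}, this forces $h\in RH(k)$.
\end{proof}

\section{Groups of type $\mathsf{A}_2\times\mathsf{A}_2\times\mathsf{A}_2$
  and $\mathsf{C}_4$}
\label{sec:fixed}

Let $k_0$ be a field containing $\omega$. We write $(a,b)$ for the
symbol algebra of degree~$3$ and for its Brauer class. Call a triple
$a_0$, $a_1$, $a_2\in k_0^\times$ \emph{admissible} if these elements
are independent in $k_0^\times/k_0^{\times3}$ and
\[
(a_0,a_1)=(a_0,a_2)=(a_1,a_2)=0\qquad\text{in $\Br(k_0)$.}
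\]
Fix an admissible triple. Let $L_0=k_0(\alpha)$ with $\alpha^3=a_0$,
and let $\rho$ be the $k_0$-automorphism of $L_0$ such that
$\rho(\alpha)=\omega\alpha$. For $i=1$, $2$, choose
$w_i\in L_0^\times$ with $N_{L_0/k_0}(w_i)=a_i$ and let
$u_i=\rho(w_i)w_i^{-1}$. Then
\begin{equation}
  \label{eq:u}
  N_{L_0/k_0}(u_i)=1\qquad\text{and}\qquad
  \rho(u_i)u_i^{-1}=a_i\,\rho(w_i)^{-3}.
\end{equation}
Since the corestriction is invariant under $\rho$, we also have
\[
\cores(u_1,u_2)=\cores\bigl(w_1,\rho^{-1}(u_2)u_2^{-1}\bigr)
=\cores(w_1,w_2^3a_2^{-1})=-(a_1,a_2)=0.
\]
Now let
\[
k=k_0((x))((y)),\qquad L=L_0\otimes_{k_0}k,\qquad D=(xu_1,yu_2)_L.
\]
The field $k$ carries a henselian valuation $v$ with value group
$\Gamma=\Z^2$ and residue field $k_0$, and $D$ is a totally ramified
division algebra. (For valuations on division algebras we refer to
\cite{TW}. Their use in this context goes back to \cite{Platonov}.) By
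the projection formula and the preceding computation,
\begin{equation}
  \label{eq:corD}
  \cores_{L/k}(D)=3(x,y)+\bigl(x,N_{L_0/k_0}(u_2)\bigr)
  +\bigl(N_{L_0/k_0}(u_1),y\bigr)+\cores(u_1,u_2)=0.
\end{equation}
We consider the anisotropic $k$-group
\[
H=R_{L/k}\bigl(\gSL_1(D)\bigr)/\gmu_3.
\]
It is the quotient of the group of pairs
$(g,\lambda)\in R_{L/k}\bigl(\gGL_1(D)\bigr)\times\Gm$ with
$\Nrd(g)=\lambda$ by the subgroup $\Gm$ of pairs $(c,c^3)$. The points
of $H$ over $k$ and over $\Lambda_k$ are therefore represented by such
pairs, and $(g,\lambda)\mapsto\lambda$ defines a homomorphism
$\delta\colon H(k)\to k^\times/k^{\times3}$.

\begin{proposition}
  \label{prop:A2}
  The group $H(k)/R$ is cyclic of order~$3$, generated by the class of
  the pair $(\alpha,a_0)$.
\end{proposition}

For the proof we have to control norms from the splitting fields of
$D$. This is done in two lemmas.

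\begin{lemma}
  \label{lem:descent}
  Let $u=u_1^iu_2^j$, where $i$ and $j$ are not both divisible by~$3$.
  Let $E_0$ be a finite extension of $k_0$ and let $c\in E_0^\times$.
  If $uc^{-1}$ is a cube in $L_0\otimes_{k_0}E_0$, then $3$ divides
  $[E_0:k_0]$ and $N_{E_0/k_0}(c)\in k_0^{\times3}$.
\end{lemma}

\begin{proof}
  We use repeatedly that an element of $E_0^\times$ which is a cube in
  $L_0\otimes E_0$ lies in $\langle a_0\rangle E_0^{\times3}$, and
  likewise for subfields of $E_0$. Let $w=w_1^iw_2^j$ and
  $b=a_1^ia_2^j$. By~\eqref{eq:u}, $\rho(u)u^{-1}=b\rho(w)^{-3}$, so
  $b$ is a cube in $L_0\otimes E_0$. Hence $E_0$ contains an element
  $\beta$ with $\beta^3=ba_0^l$ for some $l$. The field
  $E_1=k_0(\beta)$ is a cyclic cubic extension of $k_0$ not isomorphic
  to $L_0$. In particular, $3$ divides $[E_0:k_0]$.

  The element $\eta=\beta\alpha^{-l}\rho(w)^{-1}$ of the field
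  $L_1=L_0\otimes E_1$ satisfies $\eta^3=\rho(u)u^{-1}$ and
  $N_{L_1/E_1}(\eta)=1$. Hilbert's Theorem~90 yields
  $\theta\in L_1^\times$ with $\eta=\rho(\theta)\theta^{-1}$, and then
  $c_1=u\theta^{-3}$ lies in $E_1$. Since $cc_1^{-1}$ is a cube in
  $L_0\otimes E_0$, it lies in $\langle a_0\rangle E_0^{\times3}$, and
  its norm to $k_0$ is a cube. It thus suffices to see that
  $\nu=N_{E_1/k_0}(c_1)$ is a cube.

  On the one hand, $\nu=u^3N_{L_1/L_0}(\theta)^{-3}$ is a cube in
  $L_0$, so $\nu\in\langle a_0\rangle k_0^{\times3}$. On the other
  hand, let $\tau$ generate $\Gal(L_1/L_0)=\Gal(E_1/k_0)$. The element
  $\tau(c_1)c_1^{-1}$ is a cube in $L_1$, hence it lies in
  $a_0^{l'}E_1^{\times3}$ for some $l'$. Therefore
  \[
  \nu=c_1\tau(c_1)\tau^2(c_1)\in c_1^3a_0^{3l'}E_1^{\times3}
  =E_1^{\times3},
  \]
  so $\nu\in\langle ba_0^l\rangle k_0^{\times3}$. As $a_0$ and $b$ are
  independent modulo cubes, $\nu$ is a cube.
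\end{proof}

\begin{lemma}
  \label{lem:split}
  If $E$ is a finite extension of $k$ such that $D\otimes_kE$ is
  split, then $N_{E/k}(E^\times)\subset k^{\times3}$.
\end{lemma}

\begin{proof}
  Let $\Gamma_E$ be the value group and $E_0$ the residue field of
  $E$. Then $E$ is a totally ramified extension of
  $E_0\otimes_{k_0}k$ of degree $e=(\Gamma_E:\Gamma)$. The field
  factors of $L\otimes_kE$ are unramified over $E$. If $e$ were prime
  to~$3$, then $v(x)$ and $v(y)$ would be independent in
  $\Gamma_E/3\Gamma_E$ and $D\otimes_kE$ would not be split. So $3$
  divides $e$.

  Let $\lambda\in E^\times$, and let $r$ be the order of $v(\lambda)$
  in $\Gamma_E/\Gamma$. The group of $1$-units of $E$ is divisible.
  Multiplying $\lambda$ by a $1$-unit, which is a cube, we may thus
  assume
  \[
  \lambda^r=cx^iy^j\qquad\text{with $c\in E_0^\times$ and $i$,
    $j\in\Z$.}
  \]
  Then
  \begin{equation}
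    \label{eq:normlambda}
    N_{E/k}(\lambda)=
    \pm\bigl(N_{E_0/k_0}(c)\,(x^iy^j)^{[E_0:k_0]}\bigr)^{e/r}.
  \end{equation}
  This is a cube if $3$ divides $e/r$. Assume it does not. Then $3$
  divides $r$, and the $3$-primary part of $\Gamma_E/\Gamma$ is
  cyclic. By the definition of $r$, the integers $i$ and $j$ are not
  both divisible by~$3$. Choose $i'$, $j'$ such that
  $ij'-ji'\equiv1\bmod3$, and let $u=u_1^iu_2^j$ and
  $u'=u_1^{i'}u_2^{j'}$. Since $cx^iy^j$ is a cube in $E$, over each
  field factor of $L\otimes_kE$ we have
  \[
  0=D=(x^iy^ju,\,x^{i'}y^{j'}u')=(uc^{-1},\,x^{i'}y^{j'}u').
  \]
  Now $v(x^iy^j)\in3\Gamma_E$ and $\Gamma_E/\Gamma$ does not contain
  $(\Z/3\Z)^2$, hence $v(x^{i'}y^{j'})\notin3\Gamma_E$. So
  $x^{i'}y^{j'}u'$ is not a norm from an unramified cubic field
  extension. It follows that $uc^{-1}$ is a cube in $L\otimes_kE$,
  hence in $L_0\otimes_{k_0}E_0$. Lemma~\ref{lem:descent} then shows
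  that \eqref{eq:normlambda} is a cube.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:A2}]
  Let $(g,\lambda)$ represent a point in $H(\Lambda_k)$. If
  $v_P(\lambda)$ is prime to~$3$, then $D\otimes_kk(P)$ is split,
  because over a complete discretely valued field the reduced norms of
  an unramified division algebra of degree~$3$ have value divisible
  by~$3$. By~\eqref{eq:norms} and Lemma~\ref{lem:split},
  $\lambda(1)/\lambda(0)$ is a cube. Thus $\delta$ is trivial on
  $RH(k)$. Conversely, the kernel of $\delta$ is the image of
  $\gSL_1(D)(L)$. By Wang's theorem this group is generated by
  commutators of $D^\times$, so the kernel of $\delta$ is $RH(k)$.

  As $D$ is totally ramified, $\Nrd(D^\times)$ is generated by
  $L^{\times3}$, $xu_1$ and $yu_2$. If
  $(xu_1)^i(yu_2)^j\in k^\times L^{\times3}$, then \eqref{eq:u} shows
  that $a_1^ia_2^j$ is a cube in $L$, hence $3$ divides $i$ and $j$.
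  The image of $\delta$ is therefore
  $(k^\times\cap L^{\times3})/k^{\times3}$, which is the group of
  order~$3$ generated by $a_0$.
\end{proof}

We now turn to type $\mathsf{C}_4$. Adjoint groups of this type with
nontrivial $R$-equivalence classes were first found by Berhuy,
Monsurr\`o and Tignol \cite{BMT} by means of a cohomological
obstruction. We give an explicit anisotropic example in the same
spirit. By a theorem of Merkurjev \cite[Th.~1]{Merkurjev}, for any
central simple algebra with symplectic involution $(A,\sigma)$ over a
field $k$,
\begin{equation}
  \label{eq:Merk}
  \gPGSp(A,\sigma)(k)/R\cong
  \operatorname{Mult}(A,\sigma)/k^{\times2}\operatorname{Hyp}(A,\sigma).
\end{equation}
Here $\operatorname{Mult}(A,\sigma)$ is the group of multipliers of
similitudes, and $\operatorname{Hyp}(A,\sigma)$ is generated by the
norms from the finite extensions over which $\sigma$ is hyperbolic.

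\begin{proposition}
  \label{prop:C4}
  Over the rational function field $k=\C(p,q,x,y)$ there is an algebra
  with symplectic involution $(A,\sigma)$ of degree~$8$ such that
  $\gPGSp(A,\sigma)$ is anisotropic and $\gPGSp(A,\sigma)(k)/R$ is a
  nontrivial group of exponent~$2$.
\end{proposition}

\begin{proof}
  Let $Q_1$ be the quaternion algebra generated by $i$, $j$ with
  $i^2=p$, $j^2=q$ and $ij=-ji$, and let $Q_2$ be the quaternion
  algebra with parameters $x$, $y$. On the division algebra
  $B=Q_1\otimes Q_2$, let $\gamma$ be the tensor product of the
  orthogonal involution that fixes $i$ and $j$ with the canonical
  involution of $Q_2$. It is symplectic. Let $\sigma$ be the
  involution on $A=M_2(B)$ adjoint to the $\gamma$-hermitian form
  $\langle1,-i\rangle$. The diagonal matrix with entries $j$ and
  $\sqrt{-1}\,j$ is a similitude with multiplier $q$.

  Suppose $\sigma$ is hyperbolic over an extension $E$ of $k$. Then
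  $i=\gamma(g)g$ for some $g\in B_E^\times$, and taking pfaffian norms
  we get $-p=\Nrp(i)=\Nrd(g)$. Since $-1$ is a square, it follows that
  the class
  \[
  \Delta=(p)\cup[B]=(p)\cup(x)\cup(y)\in H^3(k,\Z/2\Z)
  \]
  vanishes over $E$. As $\Delta\neq0$, the form $\langle1,-i\rangle$
  is not hyperbolic over $k$, hence it is anisotropic. By the
  projection formula, $(\lambda)\cup\Delta=0$ for all
  $\lambda\in k^{\times2}\operatorname{Hyp}(A,\sigma)$. But
  $(q)\cup\Delta\neq0$, and the proposition follows
  from~\eqref{eq:Merk}.
\end{proof}

\section{Non-rational groups of type $\E$}
\label{sec:E6}

The split simply connected group of type $\E$ is the isometry group of
the cubic form
\[
\det(X)+\det(Y)+\det(Z)-\operatorname{tr}(XYZ)
\]
on triples of $3\times3$ matrices. The group $(\gSL_3)^3$ acts by
isometries:
\begin{equation}
  \label{eq:27}
  (X,Y,Z)\mapsto(g_1Xg_2^{-1},\,g_2Yg_3^{-1},\,g_3Zg_1^{-1}).
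\end{equation}
Its image $(\gSL_3)^3/\gmu_3$ is the centralizer of the element
$(\omega,1,1)$. The cyclic permutation of $X$, $Y$, $Z$ is also an
isometry, and it permutes the three factors $\gSL_3$.

Let $k=k_0((x))((y))$, $L$, $D$ and $H$ be attached to an admissible
triple as in \S\ref{sec:fixed}. Twisting by $L/k$ through the cyclic
permutation, we get a simply connected group of type ${}^1\E$
containing $R_{L/k}(\gSL_3)/\gmu_3$. The image of this subgroup in the
adjoint group is $H'=R_{L/k}(\gSL_3)/R^1_{L/k}(\gmu_3)$, where
$R^1_{L/k}(\gmu_3)$ is the kernel of the norm. There is an exact
sequence
\[
1\to\gmu_3\to H'\to R_{L/k}(\gPGL_3)\to1,
\]
whose connecting map $H^1(L,\gPGL_3)\to H^2(k,\gmu_3)$ sends an
algebra to its corestriction. By~\eqref{eq:corD}, the class of $D$
lifts to $H^1(k,H')$. Twisting again by such a lift, we obtain a
simply connected group $G_0$ of type ${}^1\E$ over $k$ that contains
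$H$. The center $\gmu_3$ of $H'$ is not affected by the twist, and it
defines an action $\varphi\colon\gmu_3\to\gAut(G_0)$ by inner
automorphisms, with fixed group $H$.

\begin{theorem}
  \label{th:inner}
  Let $G$ be the simply connected group of type ${}^1\E$ induced by
  $(G_0,\varphi)$, let $\overline G$ be its adjoint group, and let
  $F=k_0((x))((y))((t))$.
  \begin{enumerate}
  \item[(i)] The group $G(F)/R$ is cyclic of order~$3$, and it is
    generated by the center of $G$.
  \item[(ii)] Suppose $k_0$ is a number field, and let
    $M=k_0(\sqrt[3]{a_1},\sqrt[3]{a_2})$. If
    $a_0\notin k_0^{\times3}N_{M/k_0}(M^\times)$, then
    $\overline G(F)/R\neq1$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  (i) Over an algebraic closure, the pair $(\alpha,a_0)$ corresponds
  to $(1,\omega,\omega^2)\in(\gSL_3)^3$, which acts in~\eqref{eq:27}
  as a scalar. So the claim follows from Theorem~\ref{th:main} and
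  Proposition~\ref{prop:A2}.

  (ii) Let $\partial\colon\overline G(F)\to
  H^1(F,\gmu_3)=F^\times/F^{\times3}$ be the connecting map, and let
  $A$ be the Tits algebra of the $27$-dimensional representation of
  $G_F$. We first show that
  \begin{equation}
    \label{eq:Nrd}
    \partial\bigl(R\overline G(F)\bigr)\subset
    \Nrd(A^\times)F^{\times3}/F^{\times3}.
  \end{equation}
  Let $g\in\overline G(\Lambda_F)$, and let
  $\lambda\in\Lambda_F^\times$ represent its image under the
  connecting map. Suppose $v_P(\lambda)$ is prime to~$3$, and apply
  Lemma~\ref{lem:local} to $g$ over the completion of $F(s)$ at $P$.
  Unipotent elements lift to $G$, and the connecting map sends
  integral points to units. Hence $\overline G$ has over $F(P)$ a
  cocharacter that does not lift to $G$. By the tables in \cite{Tits},
  an isotropic group of type ${}^1\E$ with nonsplit Tits algebra has
  index ${}^1\mathsf{E}_{6,2}^{16}$. Its distinguished vertices are
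  $2$ and $4$ in Bourbaki's numbering, and the corresponding
  fundamental coweights lie in the coroot lattice, so all its
  cocharacters lift. Therefore $F(P)$ splits $A$. Since norms from
  splitting fields are reduced norms, \eqref{eq:Nrd} follows
  from~\eqref{eq:norms}.

  The center of $H$ is $R_{L/k}(\gmu_3)/\gmu_3$. It is an extension of
  the group $\gmu_3$ that defines $\varphi$ by the center $\gmu_3$ of
  $G_0$. It has exponent~$3$, and $\Gal(L/k)$ acts on it nontrivially.
  So the connecting maps of this extension are, up to sign, the
  cup-products with the class of $a_0$. This has two consequences.
  First, the element $\varphi(\omega)\in\overline G(F)$ is mapped by
  $\partial$ to $a_0^{\pm1}$. Second, since twisting changes the Tits
  class by the image of the cocycle under the connecting map (see
  \cite[\S31]{BoI}),
  \[
  A=A_0\pm(a_0,t)\qquad\text{in $\Br(F)$,}
  \]
  where $A_0$ is the Tits algebra of $G_0$. In view of~\eqref{eq:Nrd},
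  it remains to prove that $a_0\notin\Nrd(A^\times)F^{\times3}$.

  To this end we compute $A$. From~\eqref{eq:27} we see that
  $(A_0)_L=\pm({}^\rho D-D)$. By~\eqref{eq:u},
  \[
  {}^\rho D-D=(x,a_2)+(a_1,y)+B_1,\qquad\text{where }
  B_1=(u_1,a_2)+(a_1,u_2)+(a_1,a_2)\in\Br(L_0).
  \]
  Every $3$-torsion class in $\Br(k)$ has a unique expression
  $B+(c,x)+(c',y)+l(x,y)$ with $B\in\Br(k_0)$ of exponent dividing~$3$,
  with $c$, $c'\in k_0^\times/k_0^{\times3}$ and with $l\in\Z/3\Z$. The
  same holds over $L$. Comparing these expressions, we find
  \[
  \pm A_0=(x,a_2)+(a_1,y)+(a_0,x^iy^j)+B
  \]
  for some $i$, $j$ and some $B\in\Br(k_0)$ with $3B=0$ and
  $B_{L_0}=B_1$. In particular, $B$ is split by the field $M'=L_0M$.

  At each of the finitely many places where $B$ is not split, one of
  $a_0$, $a_1$, $a_2$ is therefore not a cube. Assign to each of these
  places the index of such an element. By Chebotarev's theorem there
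  is a further place $\mathfrak q$ at which none of the three is a
  cube. For $l=0$, $1$, $2$, let $B^{(l)}\in\Br(k_0)$ be the class
  that has the same local invariants as $B$ at the places with index
  $l$, and is split at all other places except possibly $\mathfrak q$.
  Then $B=B^{(0)}+B^{(1)}+B^{(2)}$. Moreover $B^{(l)}$ is split by
  $k_0(\sqrt[3]{a_l})$, so $B^{(l)}=(a_l,c_l)$ for some
  $c_l\in k_0^\times$. Altogether, $A$ is Brauer-equivalent to
  \[
  A'=(a_0,t_0)\otimes(a_1,t_1)\otimes(a_2,t_2)
  \]
  with $t_0\in k^\times t^{\pm1}$, $t_1\in k_0^\times y^{\pm1}$ and
  $t_2\in k_0^\times x^{\pm1}$. The values of $t_0$, $t_1$, $t_2$ form
  a basis of the value group $\Z^3$ of $F$. Hence $A'$ is a division
  algebra of degree~$27$ with residue field $M'$, and $A\cong A'$.
  Every element in ${A'}^\times$ is the product of an element of
  ${M'}^\times$, a $1$-unit, and a monomial in the standard generators
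  $j_l$ with $j_l^3=t_l$. Since $\Nrd(j_l)=t_l^9$, it follows that
  \[
  \Nrd(A^\times)\subset N_{M'/k_0}({M'}^\times)F^{\times3}
  \subset N_{M/k_0}(M^\times)F^{\times3}.
  \]
  As $k_0^\times\cap F^{\times3}=k_0^{\times3}$, the hypothesis shows
  that $a_0$ does not lie in the last group.
\end{proof}

The hypothesis of (ii) can be met. The argument is the classical one
by which a central extension obstructs the Hasse norm principle.

\begin{lemma}
  \label{lem:triple}
  The field $k_0=\Q(\omega)$ contains an admissible triple such that
  $a_0\notin k_0^{\times3}N_{M/k_0}(M^\times)$.
\end{lemma}

\begin{proof}
  By the Scholz--Reichardt construction \cite[\S2.1]{Serre}, every
  finite $3$-group is the Galois group of an extension of $\Q$ all of
  whose decomposition groups are cyclic. Apply this to the nonabelian
  group of order~$27$ and exponent~$3$, and extend scalars to $k_0$.
  We obtain a Galois extension $\widetilde M/k_0$ with this group, in
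  which every decomposition group has order $1$ or $3$. The center $C$
  of the Galois group is also its commutator subgroup, and its fixed
  field has the form $M=k_0(\sqrt[3]{a_1},\sqrt[3]{a_2})$. At each
  place, $a_1$ and $a_2$ generate a cyclic group modulo cubes. Hence
  $(a_1,a_2)$ is split everywhere locally, so $(a_1,a_2)=0$.

  Let $\theta$ be the Artin map from the id\`ele group of $M$ onto
  $C$, and write $N$ for $N_{M/k_0}$. Choose a commutator in the
  absolute Galois group of $k_0$ that restricts to a nontrivial
  element of $C$, and an id\`ele $\xi$ of $M$ that corresponds to it
  under the reciprocity map of $M$. Then $\theta(\xi)\neq1$, and the
  class of $N(\xi)$ lies in the kernel of the reciprocity map of
  $k_0$. This kernel is divisible, so the class of $N(\xi)$ is the
  class of $\eta^{27}=N(\eta^3)$ for some id\`ele $\eta$ of $k_0$.
  Replacing $\xi$ by $\xi\eta^{-3}$, we may assume that $a_0=N(\xi)$
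  lies in $k_0^\times$. Multiplying $\xi$ by an element of $M^\times$,
  we may further assume that $a_0$ has valuation~$1$ at some prime
  that splits completely in $M$. Then $a_0$, $a_1$, $a_2$ are
  independent modulo cubes. Since $a_0$ is everywhere a local norm
  from $M$, we have $(a_0,a_1)=(a_0,a_2)=0$, so the triple is
  admissible.

  Suppose $a_0=c^3N(b)$ with $c\in k_0^\times$ and $b\in M^\times$.
  Above each place of $k_0$ select one place of $M$. Let $\xi'$ be the
  id\`ele with component $c^3$ at the selected places of local
  degree~$1$, component $c$ at the selected places of local
  degree~$3$, and component $1$ elsewhere. Then $N(\xi')=c^3$.
  Moreover $\theta(\xi')=1$, because $C$ has order~$3$ and the places
  of $M$ of local degree~$3$ split completely in $\widetilde M$. The
  id\`ele $\xi(\xi'b)^{-1}$ has norm~$1$. Since the decomposition
  groups of $M/k_0$ are cyclic, Shapiro's lemma and Hilbert's
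  Theorem~90 show that it is a product of id\`eles
  $\tau(\zeta)\zeta^{-1}$ with $\tau\in\Gal(M/k_0)$. These lie in the
  kernel of $\theta$ because $C$ is central. Thus $\theta(\xi)=1$, a
  contradiction.
\end{proof}

For groups of outer type we use an automorphism of order~$2$.

\begin{theorem}
  \label{th:outer}
  Over $F=\C(p,q,x,y)((t))$ there is a simply connected group $G$ of
  type ${}^2\E$ with trivial Tits algebras such that $G(F)/R\neq1$ and
  $\overline G(F)/R\neq1$, where $\overline G$ is the adjoint group.
\end{theorem}

\begin{proof}
  The simply connected group of type $\E$ over $\C$ has an outer
  automorphism $\varphi$ of order~$2$ with fixed group $\gPGSp_8$.
  Since $\varphi$ inverts the center, which has order~$3$, the fixed
  group in the adjoint group is the same. Twist by a cocycle in
  $\gPGSp_8$ that defines the algebra with involution $(A,\sigma)$ of
  Proposition~\ref{prop:C4}. We get a simply connected group $G_0$
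  over $k=\C(p,q,x,y)$ with an outer automorphism $\varphi$ of
  order~$2$, whose fixed group in $G_0$ and in its adjoint group is
  $H=\gPGSp(A,\sigma)$. The Tits algebras of $G_0$ are trivial because
  the cocycle takes its values in the simply connected group.

  Let $G$ and $\overline G$ be the induced groups. They have outer
  type, with quadratic extension $F(\sqrt t)$. Over this extension $G$
  is isomorphic to $G_0$, so its Tits algebras are trivial. The group
  $H$ is connected and anisotropic, and $H(k)/R$ is nontrivial of
  exponent~$2$. Theorem~\ref{th:main}, applied with $m=1$ and with
  $m=3$, yields $G(F)/R\cong H(k)/R\cong\overline G(F)/R$.
\end{proof}

\begin{corollary}
  \label{cor:final}
  There are groups that are not retract rational, and in particular
  not stably rational, of each of the following kinds:
  \begin{enumerate}
  \item[(i)] simply connected of type ${}^1\E$, over $\C(w,x,y,t)$ and
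    over $\Q(\omega)(x,y,t)$;
  \item[(ii)] adjoint of type ${}^1\E$, over $\Q(\omega)(x,y,t)$;
  \item[(iii)] simply connected of type ${}^2\E$ with trivial Tits
    algebras, over $\C(p,q,x,y,t)$;
  \item[(iv)] adjoint of type ${}^2\E$ with trivial Tits algebras,
    over $\C(p,q,x,y,t)$.
  \end{enumerate}
  The groups in \textup{(i)} and \textup{(iii)} do not satisfy weak
  approximation with respect to the pair of places $t=0$, $t=\infty$.
\end{corollary}

\begin{proof}
  Over $k_0=\C(w)$ the triple $w$, $w-1$, $w+1$ is admissible by
  Tsen's theorem. Over $k_0=\Q(\omega)$ we take the triple of
  Lemma~\ref{lem:triple}. The algebra $D$ is defined over $L_0(x,y)$
  and \eqref{eq:corD} already holds over $k_0(x,y)$. So
  $(G_0,\varphi)$ can be constructed over $k_0(x,y)$, and the groups
  of Theorem~\ref{th:inner} are then defined over $k_0(x,y,t)$. The
  groups of Theorem~\ref{th:outer} are defined over $\C(p,q,x,y,t)$.
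  None of them is retract rational over $F$, hence none is retract
  rational over these subfields. For the last assertion, note that the
  pair $(\alpha,a_0)$ is defined over $k_0(x,y)$, and apply
  Corollary~\ref{cor:WA} together with Propositions~\ref{prop:A2}
  and~\ref{prop:C4}.
\end{proof}

\begin{remark}
  The examples over $\C(w,x,y,t)$ have a consequence for the complex
  simply connected group of type $\E$. Its conjugation action on
  itself is not stably birationally equivalent to any linear
  representation of the adjoint group, since otherwise all its inner
  forms over extensions of $\C$ would be stably rational.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACP}
Seidon Alsaody, Vladimir Chernousov, and Arturo Pianzola.
\newblock On the Tits--Weiss conjecture and the Kneser--Tits conjecture
  for $\mathrm{E}^{78}_{7,1}$ and $\mathrm{E}^{78}_{8,2}$ (with an
  appendix by R.~M. Weiss).
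\newblock {\em Forum Math. Sigma}, 9:e75, 2021.

\bibitem{BL}
Arnaud Beauville and Yves Laszlo.
\newblock Un lemme de descente.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 320:335--340, 1995.

\bibitem{BMT}
Gr\'egory Berhuy, Marina Monsurr\`o, and Jean-Pierre Tignol.
\newblock Cohomological invariants and $R$-triviality of adjoint
  classical groups.
\newblock {\em Math. Z.}, 248:313--323, 2004.

\bibitem{BT}
Armand Borel and Jacques Tits.
\newblock Homomorphismes ``abstraits'' de groupes alg\'ebriques simples.
\newblock {\em Ann. of Math. (2)}, 97:499--571, 1973.

\bibitem{Ces}
K\c{e}stutis \v{C}esnavi\v{c}ius.
\newblock Kneser--Tits over fields of cohomological dimension $\le2$
  (with an appendix by A.~Bouthier and F.~Scavia).
\newblock arXiv:2611.27803, 2026.

\bibitem{CM}
Vladimir Chernousov and Alexander Merkurjev.
\newblock $R$-equivalence in spinor groups.
\newblock {\em J. Amer. Math. Soc.}, 14:509--534, 2001.

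\bibitem{CP}
Vladimir Chernousov and Vladimir Platonov.
\newblock The rationality problem for semisimple group varieties.
\newblock {\em J. Reine Angew. Math.}, 504:1--28, 1998.

\bibitem{FP}
Roman Fedorov and Ivan Panin.
\newblock A proof of the Grothendieck--Serre conjecture on principal
  bundles over regular local rings containing infinite fields.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 122:169--193, 2015.

\bibitem{Garibaldi}
Skip Garibaldi.
\newblock Kneser--Tits for a rank 1 form of $E_6$ (after Veldkamp).
\newblock {\em Compos. Math.}, 143:191--200, 2007.

\bibitem{Gille:97}
Philippe Gille.
\newblock Examples of non-rational varieties of adjoint groups.
\newblock {\em J. Algebra}, 193:728--747, 1997.

\bibitem{Gille:02}
Philippe Gille.
\newblock Torseurs sur la droite affine.
\newblock {\em Transform. Groups}, 7:231--245, 2002.

\bibitem{Gille:04}
Philippe Gille.
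\newblock Sp\'ecialisation de la $R$-\'equivalence pour les groupes
  r\'eductifs.
\newblock {\em Trans. Amer. Math. Soc.}, 356:4465--4474, 2004.

\bibitem{Gille:09}
Philippe Gille.
\newblock Le probl\`eme de Kneser--Tits (S\'eminaire Bourbaki, exp.~983).
\newblock {\em Ast\'erisque}, 326:39--81, 2009.

\bibitem{GP}
Philippe Gille and Arturo Pianzola.
\newblock Torsors, reductive group schemes and extended affine Lie algebras.
\newblock {\em Mem. Amer. Math. Soc.}, 226(1063), 2013.

\bibitem{BoI}
Max-Albert Knus, Alexander Merkurjev, Markus Rost, and Jean-Pierre Tignol.
\newblock {\em The Book of Involutions}.
\newblock Amer. Math. Soc. Colloq. Publ. 44, Providence, R.I., 1998.

\bibitem{KT}
Max-Albert Knus and Jean-Pierre Tignol.
\newblock Triality and algebraic groups of type ${}^3\mathsf{D}_4$.
\newblock arXiv:1409.1718, 2014.

\bibitem{Merkurjev}
Alexander Merkurjev.
\newblock $R$-equivalence and rationality problem for semisimple adjoint
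  classical algebraic groups.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 84:189--213, 1996.

\bibitem{Platonov}
Vladimir Platonov.
\newblock The Tannaka--Artin problem and reduced $K$-theory.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 40:227--261, 1976.

\bibitem{Serre}
Jean-Pierre Serre.
\newblock {\em Topics in Galois theory}.
\newblock Jones and Bartlett, Boston, 1992.

\bibitem{Steinberg}
Robert Steinberg.
\newblock Endomorphisms of linear algebraic groups.
\newblock {\em Mem. Amer. Math. Soc.}, 80, 1968.

\bibitem{Thakur}
Maneesh Thakur.
\newblock Albert algebras and the Tits--Weiss conjecture.
\newblock arXiv:1911.04976, 2019.

\bibitem{TW}
Jean-Pierre Tignol and Adrian~R. Wadsworth.
\newblock {\em Value functions on simple algebras, and associated graded
  rings}.
\newblock Springer Monographs in Mathematics. Springer, Cham, 2015.

\bibitem{Tits}
Jacques Tits.
\newblock Classification of algebraic semisimple groups.
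\newblock In {\em Algebraic Groups and Discontinuous Subgroups}, Proc.
  Sympos. Pure Math. 9, pages 33--62. Amer. Math. Soc., Providence,
  R.I., 1966.

\end{thebibliography}
\end{document}
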